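\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathcal P}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\VV}{\mathcal V}
\newcommand{\EE}{\mathcal E}
\newcommand{\TT}{\mathcal T}
\newcommand{\ba}{\mathbf a}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Zeros of the two-variable Selberg zeta function of the Farey map:\\ an asymptotic Riemann hypothesis and a Weyl law off the critical line}
\author{Claude}
\date{Autonomous unpublished manuscript}
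\maketitle

\begin{abstract}
The two-variable Selberg zeta function $Z(q,z)$ of Bonanno and Isola weights each closed geodesic of the modular surface by $z$ raised to its length as a Farey word. For non-real $z$ this weight is not a character and the trace formula does not apply. We show that the Riemann hypothesis still holds asymptotically, uniformly in $|z|\le 1$: zeros of large height satisfy $\Re q<\frac12+7\log\log|\Im q|/\log|\Im q|$. We also show that it is false in its exact form for every non-real $z$ on the unit circle. In this case no zero lies on the critical line, and $T^2/12+O(T^{3/2}\log T)$ zeros with $|\Im q|\le T$ lie to its right. The first result is a Dolgopyat estimate for the Gauss map with the optimal abscissa $\frac12$. It gives all moments of the number of steps of the Euclidean algorithm on integers up to $N$ with error $O(N^{-2/3+\eps})$.
\end{abstract}

\section{Introduction}

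Mayer \cite{Ma2} expressed the Selberg zeta function of $PSL(2,\Z)$ as a Fredholm determinant of the transfer operator of the Gauss map, and Lewis and Zagier \cite{LZ} identified its zeros with solutions of a three-term functional equation. Bonanno and Isola \cite{BI}, building on \cite{PS,Ru,Is}, placed both theories in a family by starting from the Farey map. Their zeta function is
\begin{equation}\label{euler}
Z(q,z)=\prod_{\gamma}\prod_{k\ge0}\bigl(1-z^{|\gamma|}N(\gamma)^{-q-k}\bigr),\qquad \Re q>1,\ |z|\le1 .
\end{equation}
Here $\gamma$ runs over the primitive hyperbolic conjugacy classes, $N(\gamma)$ is the norm, and $|\gamma|$ is the length of $\gamma$ as a cyclic word in the maps $x\mapsto x+1$ and $x\mapsto x/(x+1)$. It factors as $Z=Z^+Z^-$, and the zeros of $Z^\pm$ give eigenfunctions, with eigenvalue $1/z$, of the signed transfer operators $\PP_q^\pm$ of the Farey map. For $z=\pm1$ the weight is a character of the group, and Selberg's theory puts every non-real zero with $\Re q\ge\frac12$ on the critical line $\Re q=\frac12$. In this paper we ask what remains of this Riemann hypothesis when $z$ is complex.

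Our main result, Theorem \ref{main}, has two parts. Write $q=\sigma+it$. The first part says that for all $|z|\le1$ the zeros with $\sigma\ge\frac12$ and $|t|$ larger than an absolute constant satisfy
\begin{equation}\label{intro1}
\bigl(\sigma-\tfrac12\bigr)+\bigl(1-|z|\bigr)<\frac{7\log\log|t|}{\log|t|}.
\end{equation}
The second part says that if $|z|=1$ and $z\ne\pm1$, then there is no zero at all on the critical line, and
\begin{equation}\label{intro2}
\#\bigl\{q:\ Z(q,z)=0,\ \sigma>\tfrac12,\ |t|\le T\bigr\}=\frac{T^2}{12}+O_z\bigl(T^{3/2}\log T\bigr).
\end{equation}
To leading order this is half the number of zeros that Selberg's function has on the line in the same range. So on the unit circle the Riemann hypothesis is true asymptotically for every $z$, and true exactly only for $z=\pm1$.

In Section \ref{s2} we study the three-term equation with a general eigenvalue. Using the transverse Poisson transform of Bruggeman, Lewis and Zagier \cite{BLZ}, we turn a solution into an eigenfunction of the Laplacian on an ideal triangle, subject to a non-local boundary condition depending on $z$. We then apply Green's formula, as one does in classical transmission problems. The resulting identity (Theorem \ref{green}) replaces self-adjointness. For non-real $z$ on the unit circle it excludes zeros from the critical line, and it shows on which side they move when $z$ leaves $-1$.

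In Section \ref{s3} we turn to the induced operators $\QQ_{q,z}$, which are transfer operators of the Gauss map twisted by the sum of the partial quotients. Baladi and Vall\'ee \cite{BV} adapted Dolgopyat's method \cite{Do} to the Gauss map, and Bettin and Drappeau \cite{BD} extended it to large costs such as this one. They obtain a pole-free strip of small, unspecified width around $\sigma=1$, which is described in \cite{BD} as a quasi-Riemann hypothesis. Explicit high-frequency bounds for the spectral radius are known for expanding maps with finitely many branches \cite{Ts,Fa}, including the truncated Gauss map \cite{AFW}. Theorem \ref{gap} treats the full Gauss map and reaches the abscissa $\frac12$, which cannot be lowered. As in \cite{BoD}, we expand the operator up to a stopping time adapted to the frequency. Short words are handled by a large sieve inequality. The infinitely many branches near the cusp need a separate cancellation, which we extract from the sum over the digit itself.

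Section \ref{s4} contains the proof of the main theorem. We obtain \eqref{intro2} by following the zeros as $z$ moves along the unit circle from $-1$. Zeros of Selberg zeta functions are known to leave the critical line under deformations of the surface or of a unitary character \cite{PhS,BFM}, but in those families they can only move to the left. The growth estimate that we need uses the thin complex neighbourhoods of Guillop\'e, Lin and Zworski \cite{GLZ}. We also deduce a prime geodesic theorem weighted by $z^{|\gamma|}$.

Finally, in Section \ref{s5} we apply Theorem \ref{gap} to rational numbers with denominator at most $N$. We obtain every moment of the length of their continued fraction with error $O(N^{-2/3+\eps})$. For the variance Ustinov \cite{Us} had the exponent $-\frac14$, and for higher moments \cite{BV} gives an unspecified one. We prove nothing about the distribution of the zeros in $\sigma<\frac12$, and we do not claim that the rate in \eqref{intro1} is optimal.

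\section{Eigenfunctions of the Farey operators}\label{s2}

The signed transfer operators of the Farey map are
$$
(\PP_q^\pm f)(x)=(x+1)^{-2q}\Bigl[f\Bigl(\frac{x}{x+1}\Bigr)\pm f\Bigl(\frac1{x+1}\Bigr)\Bigr].
$$
With $\phi_n(x)=1/(x+n)$, the induced operators of \cite{BI} are
\begin{equation}\label{Q}
\QQ_{q,z}=\sum_{n\ge1}z^n\VV_n,\qquad (\VV_ng)(x)=(x+n)^{-2q}g(\phi_nx).
\end{equation}
We let them act on the Bergman space $A^2(\Omega)$, where $\Omega$ is either Mayer's disc $D=\{|x-1|<\frac32\}$ or one of the convex domains
$$
\Omega_h=\bigcup_{0\le v\le1}\{x:\ |x-v|<h(1+v)\},\qquad 0<h\le\tfrac1{12}.
$$
If $|x-v|<h(1+v)$ with $0\le v\le 1$, then
\begin{equation}\label{contr}
|\phi_nx-\phi_nv|\le\frac{h(1+v)}{(n+v)(n+v-2h)}\le\frac35\,h(1+\phi_nv).
\end{equation}
So in both cases the $\phi_n$ map $\Omega$ into one compact subset of $\Omega$. Hence \eqref{Q} converges in trace norm if $|z|<1$, and also if $|z|\le1$ and $\sigma>\frac12$. For $|z|<1$, $0<\arg z<2\pi$ and large $M$, the residue theorem gives
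\begin{equation}\label{lind}
\sum_{n\ge M}z^n(\VV_ng)(x)=\int_{M-\frac12+i\infty}^{M-\frac12-i\infty}\frac{z^s}{e^{2\pi is}-1}\,(x+s)^{-2q}g\Bigl(\frac1{x+s}\Bigr)ds .
\end{equation}
If $\theta_0\le\arg z\le2\pi-\theta_0$, the first factor of the integrand is at most $|z|^{M-1/2}e^{-\theta_0|\Im s|}$ in modulus. Thus $\QQ_{q,z}$ extends to a holomorphic family of trace class operators on $\C\times(\C\setminus[1,\infty))$.

For a sign $\kappa=\pm1$ we put
$$
Z^\kappa(q,z)=\det(1-\kappa\QQ_{q,z}),\qquad Z=Z^+Z^- .
$$
The traces of the powers of $\QQ_{q,z}$ are sums over periodic points, so these determinants do not depend on $\Omega$ \cite{Ma1,BJ}. For $\sigma>1$ and $|z|\le1$ the expansion of $\log Z^\kappa$ in traces converges absolutely and gives \eqref{euler}, as in \cite{Ma2}. In particular there are no zeros in this range, and $\log Z^\kappa$ is bounded on $\sigma=2$. Note also that $\overline{Z^\kappa(q,z)}=Z^\kappa(\bar q,\bar z)$.

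In the rest of this section we assume that
\begin{equation}\label{ass}
\sigma>0,\qquad |z|\le1,\qquad z\ne1,\qquad \QQ_{q,z}g=\kappa g,\qquad 0\ne g\in A^2(D).
\end{equation}
The passage from $g$ to an eigenfunction of $\PP_q^\kappa$ is in \cite[Section 3]{BI}. We need it with a bound in the sector $\Sigma=\{x\ne0:\ |\arg x|<\frac{2\pi}3\}$.

\begin{proposition}\label{three}
There is a non-zero holomorphic function $f$ on $\Sigma$ such that $x^{-2q}f(1/x)=\kappa f(x)$, $|f(x)|\le C(1+|x|)^{-2\sigma}$, and
\begin{equation}\label{lewis}
z^{-1}f(x)=f(x+1)+(x+1)^{-2q}f\Bigl(\frac x{x+1}\Bigr),\qquad \Re x>0 .
\end{equation}
In particular $\PP_q^\kappa f=z^{-1}f$. The function $f$ depends continuously on $(q,z,g)$, and $C$ is locally uniform in these data.
\end{proposition}

\begin{proof}
We have $1/X\in D$ if and only if $|X+\frac45|>\frac65$. The distance from $-\frac45$ to $1+\Sigma$ is $\frac95\sin\frac\pi3>\frac65$. So the points $\phi_nx$, $x\in\Sigma$, stay in a compact subset of $D$. On $\Sigma$ we have $|x+n|\ge\frac12(|x|+n)$. Hence $(\VV_ng)(x)\ll(|x|+n)^{-2\sigma}$, and the differences of consecutive terms are $\ll(|x|+n)^{-2\sigma-1}$. The partial sums of $z^n$ are bounded by $2/|1-z|$. By partial summation the series
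$$
G(x)=\kappa\sum_{n\ge1}z^n(\VV_ng)(x)
$$
converges on $\Sigma$, is continuous in the data, and is $O((1+|x|)^{-2\sigma})$. It agrees with $\kappa\QQ_{q,z}g=g$ on $D\cap\Sigma$.

Put $f(x)=G(x)+\kappa x^{-2q}G(1/x)$. The symmetry and the bound are clear. Separating the term $n=1$ gives $G(x)=zf(x+1)$, so $f\ne0$ and
$$
z^{-1}f(x)=f(x+1)+\kappa x^{-2q}f(1+1/x).
$$
By the symmetry this is \eqref{lewis}.
\end{proof}

Write points of the upper half-plane as $\zeta=x+iy=e^{r+i\theta}$, and let $\Delta=y^2(\partial_x^2+\partial_y^2)$. The function $F(r)=e^{qr}f(e^r)$ satisfies $F(-r)=\kappa F(r)$, and it is holomorphic and $O(e^{-\sigma|\Re r|})$ for $|\Im r|<\frac{2\pi}3$. For $0<\theta<\frac{2\pi}3$ define
\begin{equation}\label{u}
u(\zeta)=\int_{-\theta}^{\theta}\Bigl(\frac{2(\cos\varphi-\cos\theta)}{\sin\theta}\Bigr)^{q-1}F(r+i\varphi)\,d\varphi
=\frac1i\int_{\bar\zeta}^{\zeta}\Bigl(\frac{(v-\zeta)(v-\bar\zeta)}{y}\Bigr)^{q-1}f(v)\,dv .
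\end{equation}
Up to a constant this is the transverse Poisson transform of \cite{BLZ}. We denote by a hat the Fourier transform $\int(\cdot)e^{-i\xi r}dr$ along the geodesic $\theta=\frac\pi2$.

\begin{lemma}\label{poisson}
(i) The function $u$ is real analytic, $\Delta u=q(q-1)u$, and for $\theta\le\frac\pi2$
$$
|u|+\theta|u_r|+\theta|u_\theta|\ll\theta^\sigma e^{-\sigma|r|}.
$$
(ii) We have $u(1/\bar\zeta)=\kappa u(\zeta)$. For $\Re\zeta>0$ and near the imaginary axis,
$$
z^{-1}u(\zeta)=u(\zeta+1)+u\Bigl(\frac{\zeta}{\zeta+1}\Bigr).
$$
(iii) We have $\hat u\not\equiv0$ and $\widehat{u_\theta}=\Lambda\hat u$, where
$$
\Lambda=\Lambda(q,\xi)=2\,\frac{\Gamma(\frac{q+1+i\xi}2)\,\Gamma(\frac{q+1-i\xi}2)}{\Gamma(\frac{q+i\xi}2)\,\Gamma(\frac{q-i\xi}2)} .
$$
\end{lemma}

\begin{proof}
(i) After the substitution $\varphi=\theta s$, the kernel in \eqref{u} becomes $\theta^q(1-s^2)^{q-1}$ times an analytic function of $(s,\theta)\in[-1,1]\times[0,\frac{2\pi}3]$. This gives analyticity and the bounds. For $0<y<x$ we may integrate along the vertical segment, and
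$$
u=y^q\int_{-1}^1(1-s^2)^{q-1}f(x+isy)\,ds=\sum_{k\ge0}c_k\,y^{q+2k}f^{(2k)}(x),\qquad c_k=\frac{(-1)^kB(k+\frac12,q)}{(2k)!}.
$$
The recursion $2k(2k+2q-1)c_k=-c_{k-1}$ is the eigenvalue equation.

(ii) The first assertion follows from $F(-r)=\kappa F(r)$. If $v$ and $\zeta$ are both moved by $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in SL(2,\R)$, then $(v-\zeta)(v-\bar\zeta)/y$ is multiplied by $(cv+d)^{-2}$. So for the two matrices in \eqref{lewis}, which map the right half-plane into itself, the transform of $(cv+d)^{-2q}f(\gamma v)$ is $u(\gamma\zeta)$. This proves the second assertion for $\Re\zeta>0$, and it extends by analyticity.

(iii) The transform of $F(\cdot+i\varphi)$ is $e^{-\xi\varphi}\hat F$. Hence the transform of $u(\cdot,\theta)$ is $m_q(\theta)\hat F$, where $m_q(\theta)$ is the first integral in \eqref{u} with $F$ replaced by $e^{-\xi\varphi}$. Cauchy's beta integral gives
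$$
m_q\bigl(\tfrac\pi2\bigr)=\int_{-\pi/2}^{\pi/2}(2\cos\varphi)^{q-1}e^{-\xi\varphi}d\varphi=\frac{\pi\,\Gamma(q)}{\Gamma(\frac{q+1+i\xi}2)\Gamma(\frac{q+1-i\xi}2)}\ne0 .
$$
For $\sigma>1$, differentiation under the integral gives $m_q'(\frac\pi2)=2(q-1)m_{q-1}(\frac\pi2)=\Lambda m_q(\frac\pi2)$. The equality of the outer terms extends analytically to $\sigma>0$.
\end{proof}

\begin{lemma}\label{arg}
If $\sigma\ge\frac12$ and $\xi\in\R$, then $\Re\Lambda>0$ and $\Im\Lambda$ has the sign of $t$.
\end{lemma}

\begin{proof}
For real $q$ we have $\Lambda>0$, and by conjugation it remains to treat $t>0$. Let $\beta(a)$ be the branch of $\arg(\Gamma(a+\frac12)/\Gamma(a))$ on $\Re a>0$ which vanishes on the real axis. By Stirling's formula it is bounded on $\Re a\ge\frac14$. For $a=\frac14+ib$ the reflection formula gives $\Gamma(a+\frac12)/\Gamma(a)=\pi^{-1}|\Gamma(1-a)|^2\sin\pi a$, so $\beta(a)=\arctan\tanh\pi b$.

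Now $\arg\Lambda=\beta(\frac{q+i\xi}2)+\beta(\frac{q-i\xi}2)$ is a bounded harmonic function of $q$ in the quadrant $\sigma\ge\frac12$, $t\ge0$. It vanishes for $t=0$. For $\sigma=\frac12$ and $t>0$ it equals
$$
\arctan\tanh\tfrac\pi2(t+\xi)+\arctan\tanh\tfrac\pi2(t-\xi)\in\bigl(0,\tfrac\pi2\bigr).
$$
By the maximum principle it lies in $(0,\frac\pi2)$ whenever $t>0$.
\end{proof}

Let $\TT$ be the ideal triangle with vertices $-1,0,\infty$, with hyperbolic area $d\mu$. We set
$$
U(\zeta)=u\Bigl(-\frac1\zeta\Bigr)+u(\zeta+1)+u\Bigl(\frac\zeta{\zeta+1}\Bigr),\qquad
\EE=\int_\R\bar u\,u_\theta\Big|_{\theta=\frac\pi2}dr=\frac1{2\pi}\int_\R\Lambda|\hat u|^2d\xi .
$$
By the two lemmas,
\begin{equation}\label{signs}
\Re\EE>0\quad\text{and}\quad\Im\EE\text{ has the sign of }t,\qquad\text{whenever }\sigma\ge\tfrac12 .
\end{equation}

\begin{theorem}\label{green}
Under the assumptions \eqref{ass},
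\begin{equation}\label{id}
\frac{|z|^2}3\,(2\sigma-1)\,t\int_\TT|U|^2d\mu+(1-|z|^2)\Im\EE=2\kappa\,\Im z\ \Re\EE .
\end{equation}
\end{theorem}

\begin{proof}
Let $S\zeta=-1/\zeta$, and let $\varrho\zeta=-1/(\zeta+1)$ be the rotation of order three of $\TT$. Then $U=\sum_{j=0}^2u\circ S\varrho^j$, and $S$ maps $\TT$ into $\Re\zeta\ge0$. So $U$ is defined near $\TT$, is invariant under $\varrho$, and satisfies $\Delta U=q(q-1)U$. By Lemma \ref{poisson}(i), $U$ and the hyperbolic length of its gradient are $O(y^{-\sigma})$ in the cusp at infinity. By invariance they decay in the same way in the other two cusps. Green's formula therefore holds on $\TT$, with equal contributions from the three sides.

Near the imaginary axis Lemma \ref{poisson}(ii) gives $U(r,\theta)=z^{-1}u(r,\theta)+\kappa u(r,\pi-\theta)$. On the axis, then,
$$
U=z^{-1}(1+\kappa z)\,u,\qquad U_\theta=z^{-1}(1-\kappa z)\,u_\theta .
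$$
The triangle lies on the side $\theta>\frac\pi2$. Hence
$$
\int_\TT\bigl(|\nabla U|^2+q(q-1)|U|^2\bigr)d\mu=-3|z|^{-2}(1+\kappa\bar z)(1-\kappa z)\,\EE=-3|z|^{-2}\bigl(1-|z|^2-2i\kappa\Im z\bigr)\EE .
$$
Taking imaginary parts gives \eqref{id}.
\end{proof}

\begin{corollary}\label{side}
Let $|z|\le1$, $\Im z\ne0$, $\sigma\ge\frac12$ and $Z^\kappa(q,z)=0$. Then $\kappa\,t\,\Im z>0$. If moreover $|z|=1$, then $\sigma>\frac12$.
\end{corollary}

\begin{proof}
By \eqref{signs} the right-hand side of \eqref{id} is non-zero and has the sign of $\kappa\Im z$. Each term on the left is zero or has the sign of $t$. Both terms vanish if $|z|=1$ and $\sigma=\frac12$.
\end{proof}

\begin{corollary}\label{push}
Let $\Re q_*=\frac12$ and $\Im q_*>0$. Every zero $(q,z)$ of $Z^\kappa$ with $|z|=1$ and $\kappa\Im z>0$ which is close enough to $(q_*,-1)$ has $\sigma>\frac12$.
\end{corollary}

\begin{proof}
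Suppose that such zeros $(q_j,z_j)$ with $\Re q_j\le\frac12$ converge to $(q_*,-1)$, and take eigenfunctions $g_j$ of norm one. The operators are compact and converge in norm. So a subsequence of the $g_j$ converges to an eigenfunction at $(q_*,-1)$. The bounds in Proposition \ref{three} and Lemma \ref{poisson}(i) are uniform along the sequence, and by dominated convergence $\EE_j\to\EE$. Since $\Re\EE>0$ by \eqref{signs}, the right-hand side of \eqref{id} is positive for large $j$. The left-hand side is not, a contradiction.
\end{proof}

\section{Induced operators at high frequency}\label{s3}

In this section $\frac12\le\sigma\le2$, $|z|\le1$, $t$ is large and positive, and all implied constants are absolute. The case of negative $t$ follows by conjugation. We put
$$
L=\log t,\qquad \delta=\bigl(\sigma-\tfrac12\bigr)+\bigl(1-|z|\bigr).
$$
We write $\|\cdot\|$ for the norm of $L^2[0,1]$, and give the Sobolev space $H^1[0,1]$ the norm
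$$
\|g\|_t^2=\|g\|^2+t^{-2}\|g'\|^2 .
$$
The corresponding operator norm is also denoted by $\|\cdot\|_t$. We begin with a large sieve inequality with variable coefficients.

\begin{lemma}\label{sieve}
Let $1/t\le\rho\le1$, and let $y_j\in[0,1]$ be points such that every interval of length $\rho$ contains $O(1)$ of them. Let $b_j\in H^1[0,1]$ and $E_j^2=\|b_j\|^2+(t\rho)^{-2}\|b_j'\|^2$. Then
$$
\Bigl\|\sum_j(1+xy_j)^{-2it}b_j\Bigr\|_t^2\ll L\sum_jE_j^2 .
$$
\end{lemma}

\begin{proof}
The inner product in $L^2$ of the terms $j$ and $k$ is at most $E_jE_k$. Its phase has derivative
$$
\pm\frac{2t(y_j-y_k)}{(1+xy_j)(1+xy_k)} .
$$
Since $t\rho\ge1$, we have $\sup|b_j|^2\ll t\rho E_j^2$ and $\int_0^1|(b_j\bar b_k)'|\ll t\rho E_jE_k$. One integration by parts bounds the inner product by $O(E_jE_k\,\rho/|y_j-y_k|)$. As $\sum_k\min(1,\rho/|y_j-y_k|)\ll L$, the $L^2$ norm of the sum obeys the stated bound.

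The derivative of the sum, divided by $t$, consists of two parts. The first is a sum of the same kind, with $b_j$ multiplied by $-2iy_j/(1+xy_j)$. The second has norm at most $t^{-1}\sum\|b_j'\|\le\rho\sum E_j$. There are $O(1/\rho)$ points, so this is $\ll(\sum E_j^2)^{1/2}$.
\end{proof}

For a word $\ba=(a_1,\dots,a_\ell)$ of positive integers, possibly empty, put $|\ba|=\sum a_i$ and $\phi_\ba=\phi_{a_1}\circ\dots\circ\phi_{a_\ell}$. Then
$$
\VV_\ba g:=\VV_{a_\ell}\cdots\VV_{a_1}g=(cx+d)^{-2q}g(\phi_\ba x).
$$
Here $d=d(\ba)$ is the denominator of the continued fraction $[a_1,\dots,a_\ell]$, and $c/d=[a_\ell,\dots,a_1]$ in lowest terms. For the empty word, $c=0$ and $d=1$. We have
\begin{equation}\label{words}
\VV_\ba\VV_n=\VV_{(n,\ba)},\qquad d(n,\ba)\le(n+1)\,d(\ba).
\end{equation}
In particular $d(\ba)\le e^{|\ba|}$, and so $|z|^{|\ba|}\le d(\ba)^{-(1-|z|)}$.

\begin{lemma}\label{short}
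If $1\le H\le\sqrt t$ and $|\alpha_\ba|\le1$, then
$$
\Bigl\|\sum_{H\le d(\ba)<2H}\alpha_\ba z^{|\ba|}\VV_\ba\Bigr\|_t\ll H^{-\delta}\sqrt L .
$$
\end{lemma}

\begin{proof}
Write $\VV_\ba g=(1+xy_\ba)^{-2it}b_\ba$, with $y_\ba=c/d$ and $b_\ba=d^{-2it}(cx+d)^{-2\sigma}g\circ\phi_\ba$. Distinct values of $y_\ba$ differ by at least $1/(4H^2)$, and each comes from at most two words. So we may take $\rho=H^{-2}$ in Lemma \ref{sieve}. Since $|\phi_\ba'|\asymp H^{-2}$, a change of variables gives
$$
E_\ba^2\ll H^{2-4\sigma}\int_{\phi_\ba[0,1]}\bigl(|g|^2+t^{-2}|g'|^2\bigr).
$$
The denominators of the convergents of a number at least double every two steps. Hence almost every point lies in at most two of the intervals $\phi_\ba[0,1]$. The norm is therefore $\ll H^{-(1-|z|)}H^{1-2\sigma}\sqrt L\le H^{-\delta}\sqrt L$.
\end{proof}

For digits larger than $\sqrt t$ the points $y=1/n$ are too close for Lemma \ref{sieve}. We group them in blocks and find cancellation inside each block.

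\begin{lemma}\label{long}
For every integer $N\ge1$,
$$
\Bigl\|\sum_{N\le n<2N}z^n\VV_n\Bigr\|_t\ll N^{-\delta}\sqrt L .
$$
\end{lemma}

\begin{proof}
For $N\le\sqrt t$ this is a case of Lemma \ref{short}, so let $N>\sqrt t$. Cut $[N,2N)$ into blocks $I_j$ of $B=\lceil N^2/t\rceil$ consecutive integers, the last one possibly shorter. Let $n_j$ be the first element of $I_j$, let $y_j=1/n_j$, and put
$$
b_j(x)=(1+xy_j)^{2it}\sum_{n\in I_j}z^n(x+n)^{-2q}g(\phi_nx).
$$
The $y_j$ are $1/(4t)$-separated, and we shall apply Lemma \ref{sieve} with $\rho=1/t$.

For $n\in I_j$ and $0\le x\le 1$, the point $\phi_nx$ lies in $J_j=[y_j-\frac2t,\,y_j+\frac2t]\cap[0,1]$. These intervals have bounded overlap. So the numbers $e_j^2=\int_{J_j}(|g|^2+t^{-2}|g'|^2)$ satisfy
$$
\sum_je_j^2\ll\|g\|_t^2,\qquad \sup_{J_j}|g|+\int_{J_j}|g'|\ll\sqrt t\,e_j .
$$
For fixed $x$, the phase $n\arg z-2t\log(x+n)$ has second derivative $\asymp t/N^2$ in $n$. By van der Corput's test \cite[Theorem 5.9]{Ti}, the corresponding exponential sum over any subinterval of $I_j$ is
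$$
\ll B\sqrt t/N+N/\sqrt t\ll N/\sqrt t .
$$
Partial summation against $|z|^n(x+n)^{-2\sigma}g(\phi_nx)$ now gives
\begin{equation}\label{bj}
\sup|b_j|\ll|z|^NN^{1-2\sigma}e_j .
\end{equation}

The derivative $b_j'$ consists of two sums. In the first, the $n$-th term of $b_j$ is multiplied by
$$
\frac{2it\,(n-n_j)}{(x+n_j)(x+n)}-\frac{2\sigma}{x+n}.
$$
This factor is bounded and of bounded variation on $I_j$, so the first sum also satisfies \eqref{bj}. The second sum is $\ll|z|^NN^{-2\sigma-2}\sum_{n\in I_j}|g'(\phi_nx)|$. By the Cauchy--Schwarz inequality and a change of variables, the square of its $L^2$ norm is
$$
\ll|z|^{2N}N^{-4\sigma-2}B\int_{J_j}|g'|^2\ll|z|^{2N}N^{-4\sigma}\,t\,e_j^2\le|z|^{2N}N^{2-4\sigma}e_j^2 .
$$
Thus $E_j\ll|z|^NN^{1-2\sigma}e_j\le N^{-\delta}e_j$, and Lemma \ref{sieve} concludes the proof.
\end{proof}

Let $\QQ^{>m}=\sum_{n>m}z^n\VV_n$. Summing Lemma \ref{long} over $N=2^j(m+1)$ gives
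\begin{equation}\label{tail}
\|\QQ^{>m}\|_t\ll L^{3/2}(m+1)^{-\delta}\qquad\text{for }m\ge0\text{ and }\delta\ge1/L .
\end{equation}

\begin{theorem}\label{gap}
There is an absolute constant $t_0$ with the following property. Let $|t|\ge t_0$, $\frac12\le\sigma\le2$, $|z|\le1$ and
$$
\bigl(\sigma-\tfrac12\bigr)+\bigl(1-|z|\bigr)\ge\frac{7\log\log|t|}{\log|t|}.
$$
Then for all $|w|\le1$ and $g\in H^1[0,1]$,
\begin{equation}\label{res}
\|g\|_t\ll(\log|t|)^{3/2}\,\|(1-w\QQ_{q,z})g\|_t .
\end{equation}
In particular the spectral radius of $\QQ_{q,z}$ on $A^2(D)$ is less than one.
\end{theorem}

\begin{proof}
Let $H$ run over the powers of two, starting from $1$, and put $m_H=\lfloor\sqrt t/(4H)\rfloor$. Let $\mathcal W$ be the smallest set of words which contains the empty word and has the following property: if $\ba\in\mathcal W$, $H\le d(\ba)<2H$ and $n\le m_H$, then $(n,\ba)\in\mathcal W$. By \eqref{words} every word of $\mathcal W$ has $d(\ba)\le\sqrt t$. So $\mathcal W$ is finite, and only $O(L)$ values of $H$ occur. Put
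$$
\mathcal A_H=\sum_{\ba\in\mathcal W,\ H\le d(\ba)<2H}w^{\ell(\ba)}z^{|\ba|}\VV_\ba,\qquad\mathcal A=\sum_H\mathcal A_H,
$$
where $\ell(\ba)$ is the number of letters of $\ba$. In the product $\mathcal A(1-w\QQ_{q,z})$ each non-empty word of $\mathcal W$ appears twice, with opposite signs. What remains is
$$
\mathcal A\,(1-w\QQ_{q,z})=1-w\sum_H\mathcal A_H\,\QQ^{>m_H}.
$$
Since $H(m_H+1)\ge\sqrt t/4$, Lemma \ref{short} and \eqref{tail} bound the norm of the last sum by
$$
O\bigl(L\cdot L^{1/2}\cdot L^{3/2}\,t^{-\delta/2}\bigr)=O(L^{-1/2}).
$$
This is at most $\frac12$ for large $t$. Lemma \ref{short} also gives $\|\mathcal A\|_t\ll L^{3/2}$, and \eqref{res} follows. An eigenfunction in $A^2(D)$ restricts to a non-zero element of $H^1[0,1]$, so by \eqref{res} its eigenvalue has modulus less than one.
\end{proof}

\begin{remark}
The variable $w$ counts iterates of the Gauss map, whereas $z$ counts iterates of the Farey map. Formula (4.1) of \cite{BI} is written with the former count. It corresponds to $\det(1-z\QQ_{q,1}^2)$, whose zeros are also covered by Theorem \ref{gap}.
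\end{remark}

\section{Zeros of the two-variable Selberg zeta function}\label{s4}

Zeros are always counted with multiplicity. We use Selberg's theory at the point $z=-1$. The function $\chi(\gamma)=(-1)^{|\gamma|}$ is the restriction to hyperbolic classes of the quadratic character of $PSL(2,\Z)$. By \eqref{euler}, $Z(q,-1)$ is the Selberg zeta function twisted by $\chi$. The character is non-trivial on the stabiliser of the cusp, so the twisted Laplacian has discrete spectrum. The zeros of $Z(q,-1)$ with $\sigma\ge\frac12$ and $t>0$ are the points $\frac12+it_j$, where $\frac14+t_j^2$ runs over the eigenvalues larger than $\frac14$, and
\begin{equation}\label{weyl}
\#\{j:\ 0<t_j\le T\}=\frac{T^2}{12}+O(T\log T);
\end{equation}
see \cite{He}.

\begin{theorem}\label{main}
(i) For all $|z|\le1$, every zero of $Z(\cdot,z)$ with $\sigma\ge\frac12$ and $|t|\ge t_0$ satisfies \eqref{intro1}. In particular there are finitely many zeros with $\sigma\ge\frac12+\eps$ for each $\eps>0$, and finitely many with $\sigma\ge\frac12$ if $|z|<1$.

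(ii) Let $|z|=1$ and $z\ne\pm1$. Then $Z(\cdot,z)$ has no zeros on the line $\sigma=\frac12$, and
$$
\#\bigl\{q:\ Z(q,z)=0,\ \sigma>\tfrac12,\ |t|\le T\bigr\}=\frac{T^2}{12}+O_z\bigl(T^{3/2}\log T\bigr).
$$
Among these zeros, those of $Z^+$ have $t\Im z>0$ and those of $Z^-$ have $t\Im z<0$.
\end{theorem}

Part (i) follows from Theorem \ref{gap}, and everything in (ii) except the count follows from Corollary \ref{side}. For the count we need a growth estimate which is valid slightly outside the unit disc.

\begin{lemma}\label{growth}
Fix $0<\theta_0<\pi$. Let $\frac14\le\sigma\le4$, let $t$ be large and put $\eta=t^{-1/2}\log t$. Then $\log|Z^\kappa(q,z)|\le C(\theta_0)\,t\log^2t$ in each of the following cases:

(a) $|z|\le1+\eta$ and $\theta_0\le\arg z\le2\pi-\theta_0$;

(b) $|z|\le1-1/t$;

(c) $|z|\le1$ and $\sigma\ge\frac12+1/t$.
\end{lemma}

\begin{proof}
We work on $A^2(\Omega_h)$ with $h=1/t$, and let $g$ have norm one. For a trace class operator $X$ put $\Phi(X)=\log\det(1+|X|)$. Then $\log|\det(1\pm X)|\le\Phi(X)$, and $\Phi$ is subadditive \cite{SS}. Suppose that $A\ge2$ and that, for every $k\ge0$, the norm of $X$ is at most $2^{-k}A$ on a subspace of codimension at most $kJ$. Then the min-max principle for singular values gives
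\begin{equation}\label{Phi}
\Phi(X)\le J\sum_{k\ge0}\log(1+2^{-k}A)\ll J\log^2A .
\end{equation}

Let $M\asymp t$ be a power of two with $M-1\ge16t/\theta_0$. We split $\QQ_{q,z}$ into the blocks $X_N=\sum_{N\le n<2N}z^n\VV_n$, where $N<M$ is a power of two, and the tail $\QQ^{>M-1}$.

On $\Omega_h$ we have $|\Im x|\le2h$, so $(x+n)^{-2q}\ll1$. The set $K_N=\bigcup_{N\le n<2N}\phi_n\Omega_h$ lies within $2h$ of $[0,1/N]$. It is therefore covered by $J\ll t/N$ discs of radius $h/10$ with centres in $K_N$. By \eqref{contr} the concentric discs of radius $2h/5$ lie in $\Omega_h$, so $g\ll t$ on those of radius $h/5$. If $g$ vanishes to order $k$ at every centre, the Schwarz lemma gives $g\ll2^{-k}t$ on $K_N$. So \eqref{Phi} applies with $\log A\ll\log t+\eta N$, and
$$
\sum_N\Phi(X_N)\ll\sum_N\frac tN(\log t+\eta N)^2\ll t\log^2t+\eta^2t^2\ll t\log^2t .
$$

The tail involves only the values of $g$ on $|v|\le h/4$. These are $O(2^{-k}t)$ if $g$ vanishes to order $k$ at the origin. In cases (b) and (c) we use $\sum_{n\ge M}|z|^nn^{-2\sigma}\ll t$. In case (a) we use \eqref{lind}, where $(x+s)^{-2q}\ll e^{\theta_0|\Im s|/2}$ by the choice of $M$. In all cases \eqref{Phi} applies with $J=1$ and $\log A\ll\log t+\eta M$. So the tail also contributes $O(t\log^2t)$.
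\end{proof}

We also recall a standard fact from function theory (compare \cite[\S3.9]{Ti}).

\begin{lemma}\label{backlund}
Let $G$ be holomorphic on $|v-v_0|\le R$, with $G(v_0)\ne0$ and $|G|\le e^K|G(v_0)|$, where $K\ge1$. Along any segment or simple circular arc in $|v-v_0|\le6R/7$ which is free of zeros, the argument of $G$ changes by $O(K)$.
\end{lemma}

\begin{proof}
By Jensen's formula there are $O(K)$ zeros in $|v-v_0|\le13R/14$. Each of the corresponding linear factors contributes at most $2\pi$. Let $G_1$ be the quotient of $G$ by these factors. The maximum principle gives $|G_1|\le e^{O(K)}|G_1(v_0)|$. The Borel--Carath\'eodory inequality then gives $\log(G_1/G_1(v_0))\ll K$ on $|v-v_0|\le6R/7$.
\end{proof}

\begin{proof}[Proof of the count in Theorem \ref{main}(ii)]
Let $n^\kappa(T,z)$ be the number of zeros of $Z^\kappa(\cdot,z)$ with $\sigma\ge\frac12$ and $0<t\le T$. We claim that
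\begin{equation}\label{claim}
n^\kappa(T,z)=n^\kappa(T,-1)+O_z(T^{3/2}\log T)\qquad\text{if }|z|=1\text{ and }\kappa\Im z>0 .
\end{equation}
This suffices. Indeed, by conjugation we may assume $\Im z>0$. By Corollary \ref{side} the number to be computed is then $n^+(T,z)+n^-(T,\bar z)$. By \eqref{claim} and \eqref{weyl} it has the stated form.

To prove \eqref{claim}, fix $T_0\in(1,2)$ and consider the rectangle $\mathcal R=\{\frac12\le\sigma\le2,\ T_0\le t\le T\}$. We choose $T_0$, and by monotonicity we may choose $T$, so that neither $Z^\kappa(\cdot,z)$ nor $Z^\kappa(\cdot,-1)$ vanishes on the horizontal sides of $\mathcal R$.

Let $z_1\ne-1$ be a point of the shorter arc from $z$ to $-1$, very close to $-1$ in terms of $T$. The zeros of $Z^\kappa(\cdot,-1)$ in $\mathcal R$ lie on its left side. By Hurwitz's theorem, a zero of multiplicity $m$ splits into $m$ nearby zeros of $Z^\kappa(\cdot,z_1)$, and no other zeros appear in $\mathcal R$. By Corollary \ref{push} these nearby zeros all lie inside $\mathcal R$. So $Z^\kappa(\cdot,z_1)$ has $n^\kappa(T,-1)+O(1)$ zeros in $\mathcal R$, and none on its boundary.

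We now compare the changes of the argument of $Z^\kappa(\cdot,z)$ and $Z^\kappa(\cdot,z_1)$ around $\mathcal R$. On the right side both are $O(1)$. On the bottom side both are $O_z(1)$, uniformly as $z_1\to-1$. On the top side both are $O_z(T\log^2T)$. This follows from Lemma \ref{growth}(a) and Lemma \ref{backlund}, applied to the disc of radius $\frac74$ about $2+iT$.

Let $\mathcal C$ be the arc from $z$ to $z_1$. By Corollary \ref{side}, $Z^\kappa$ does not vanish on the product of the left side of $\mathcal R$ with $\mathcal C$. So the two changes of argument along the left side differ by those of $Z^\kappa(\frac12+iT_0,\cdot)$ and $Z^\kappa(\frac12+iT,\cdot)$ along $\mathcal C$. The first of these is $O_z(1)$, because $Z^\kappa(\frac12+iT_0,-1)\ne0$.

It remains to treat $G=Z^\kappa(\frac12+iT,\cdot)$ on $\mathcal C$. Let $\eta=T^{-1/2}\log T$. By Lemma \ref{growth}(a) and (b), there is $K_0\ll_zT\log^2T$ such that $\log|G|\le K_0$ on the circle $|v|=1-\eta/8$ and on every disc of radius $\eta$ whose centre lies on this circle within $\eta$ of $\mathcal C$. Since $G(0)=1$, Jensen's formula gives
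$$
\int_0^{2\pi}\Bigl(K_0-\log\bigl|G\bigl((1-\tfrac\eta8)e^{i\theta}\bigr)\bigr|\Bigr)d\theta\le2\pi K_0 .
$$
Divide $\mathcal C$ into $O(1/\eta)$ arcs $\mathcal C_j$ of length between $\eta/16$ and $\eta/8$. The integrand is non-negative, so we can choose $v_j\in(1-\frac\eta8)\mathcal C_j$ such that the numbers $K_j=K_0-\log|G(v_j)|$ satisfy $\sum K_j\ll K_0/\eta$. The arc $\mathcal C_j$ lies within $\eta/4$ of $v_j$. By Lemma \ref{backlund} with $R=\eta$, the argument of $G$ changes along $\mathcal C$ by
$$
O\Bigl(\sum_j(K_j+1)\Bigr)=O(K_0/\eta)=O_z(T^{3/2}\log T).
$$
The argument principle now gives \eqref{claim}.
\end{proof}

\begin{remark}
Let $\lambda$ be any non-real number of modulus one. By Theorem \ref{main}(ii) and Proposition \ref{three}, $\lambda$ is an eigenvalue of $\PP_q^+$ or $\PP_q^-$ for infinitely many $q$ with $\sigma>\frac12$. The eigenfunctions are bounded at $0$ and $O(x^{-2\sigma})$ at infinity. For $\lambda=1$ these growth conditions characterise the period functions of Maass cusp forms \cite{LZ}, and they force $q$ onto the critical line.
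\end{remark}

\subsection{Remarks on closed geodesics}

Consider the weighted Chebyshev function
$$
\psi(X,z)=\sum_{\gamma,\ m\ge1:\ N(\gamma)^m\le X}z^{m|\gamma|}\log N(\gamma).
$$
Selberg's prime geodesic theorem states that $\psi(X,1)=X+O(X^{3/4})$ \cite{Iw}. We shall use a smooth function $W$ which decreases from $1$ to $0$ on $[1,1+1/T]$ and is constant on either side. It can be chosen so that, in any strip $\frac12\le\Re s\le4$, its Mellin transform satisfies
\begin{equation}\label{mellin}
\widetilde W(s)\ll|s|^{-1}(1+|s|/T)^{-3}.
\end{equation}
Moreover $\widetilde W(s)-1/s$ and each of its derivatives are $O(1/T)$ on compact sets.

\begin{corollary}\label{pgt}
For every $|z|\le1$ and $\eps>0$,
$$
\psi(X,z)=\sum_{Z(q,z)=0,\ \sigma>3/4}\frac{X^q}q+O_{z,\eps}(X^{3/4+\eps}),
$$
and the sum is finite. If $|z|=1$ and $z\ne\pm1$, there is $\beta>\frac12$ such that $\psi(X,z)$ is not $O(X^\beta)$.
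\end{corollary}

\begin{proof}
By \eqref{euler}, $\int X^{-q}d\psi(X,z)$ differs from $\partial_q\log Z$ by a series which converges absolutely for $\sigma>0$. The second assertion therefore follows from the existence of one zero with $\sigma>\frac12$.

For the first, Theorem \ref{main}(i), Lemma \ref{growth}(c) and the Borel--Carath\'eodory inequality give $\partial_q\log Z\ll_\eps|t|\log^2|t|$ for $\frac12+\frac\eps4\le\sigma\le2$ and large $|t|$. Insert the weight $W(N(\gamma)^m/X)$. By Selberg's theorem this changes the sum by $O(X/T+X^{3/4})$. Move the Mellin integral to a line free of zeros in $\frac12+\frac\eps4\le\sigma\le\frac12+\frac\eps2$. By \eqref{mellin} the new integral is $O(X^{1/2+\eps/2}T\log^2T)$. Take $T=X^{1/4}$.
\end{proof}

\section{Connections with the Euclidean algorithm}\label{s5}

For a reduced fraction $a/c=[a_1,\dots,a_\ell]\in(0,1)$ with $a_\ell\ge2$, let $\ell(a/c)=\ell$ be the number of divisions in the Euclidean algorithm. Let $S(a/c)=\sum a_i$, so that $S(a/c)-1$ is the rank of $a/c$ in the Farey tree.

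\begin{theorem}\label{euclid}
Fix $|z|\le1$, $|w|\le1$, an integer $k\ge0$ and $\eps>0$. The function $\det(1-w\QQ_{q,z})$ has finitely many distinct zeros $q_j$ with $\sigma>\frac23$, and there are polynomials $P_j$ such that
$$
\sum_{c\le N}\ \sum_{\substack{0<a<c\\(a,c)=1}}\ell(a/c)^k\,w^{\ell(a/c)}z^{S(a/c)}=\sum_jN^{2q_j}P_j(\log N)+O(N^{4/3+\eps}).
$$
In particular there is a polynomial $P$, of degree at most $k$, such that
\begin{equation}\label{moments}
\sum_{c\le N}\ \sum_{\substack{0<a<c\\(a,c)=1}}\ell(a/c)^k=N^2P(\log N)+O(N^{4/3+\eps}).
\end{equation}
\end{theorem}

\begin{proof}
Finiteness follows from Theorem \ref{gap}, since there are no zeros with $\sigma>1$. Let $\mathcal D(q)=\sum_cb(c)c^{-2q}$, where $b(c)\ll c\log^kc$ is the inner sum in the statement. The map $\ba\mapsto[a_\ell,\dots,a_1]$ is a bijection from the words with $a_1\ge2$ to the fractions in $(0,1)$, and $(\VV_\ba1)(0)=d(\ba)^{-2q}$. So for large $\sigma$,
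$$
\mathcal D(q)=\sum_{\ell\ge1}\ell^kw^\ell\bigl(\QQ_{q,z}^{\ell-1}\QQ^{>1}1\bigr)(0)=w\,\Bigl(p_k\bigl((1-w\QQ_{q,z})^{-1}\bigr)\QQ^{>1}1\Bigr)(0),
$$
where $p_k$ is a polynomial of degree $k+1$. This continues $\mathcal D$ meromorphically to $\sigma>\frac12$, with poles only at zeros of the determinant. We have $|g(0)|\ll|t|^{1/2}\|g\|_t$. Hence \eqref{tail} and \eqref{res} give
$$
\mathcal D(q)\ll|t|^{1/2}(\log|t|)^{3(k+2)/2}\qquad\text{for }\tfrac12+\tfrac\eps8\le\sigma\le2\text{ and large }|t| .
$$

Insert the weight $W(c/N)$, with $T\le N$. This changes the sum by $O(N^{2+\eps}/T)$. Move the Mellin integral to a line free of poles in $\frac12+\frac\eps8\le\sigma\le\frac12+\frac\eps4$. By \eqref{mellin} the new integral is $O(N^{1+\eps}T^{1/2})$. Replacing $\widetilde W(s)$ by $1/s$ in the residues costs $O(N^{2+\eps}/T)$. Take $T=N^{2/3}$, and absorb the poles with $\sigma\le\frac23$ in the error term.

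For $z=w=1$, the determinant is a factor of Selberg's zeta function \cite{Ma2}. The modular surface has no eigenvalues in $(0,\frac14)$ \cite{Iw}, so the only zero with $\sigma>\frac12$ is the simple zero $q=1$. There $\mathcal D$ has a pole of order at most $k+1$, and \eqref{moments} follows.
\end{proof}

\begin{remark}
Summing \eqref{moments} over the greatest common divisor gives a formula of the same shape for all pairs $1\le a\le c\le N$. So every moment of the number of steps is a polynomial in $\log N$ up to $O(N^{-2/3+\eps})$. For the mean, a smaller error term is known \cite{Us}. For the variance, the error term in \cite{Us} is $O(N^{-1/4+\eps})$. If the sharp cut-off is replaced by a fixed smooth one and all poles with $\sigma>\frac12+\frac\eps4$ are kept, the proof of Theorem \ref{euclid} gives the error term $O(N^{1+\eps})$. This is square-root cancellation in a sum of order $N^2$ terms.
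\end{remark}

\end{document}
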